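# Vlasov–Poisson equation with mobile ions: nonlinear instability of every current-carrying Maxwellian plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional electron-ion Vlasov–Poisson system on a circle, close to a homogeneous stationary state. We prove that a Maxwellian plasma is Lyapunov stable if and only if it carries no current: any drift between the species, however far below the linear threshold, makes it unstable, as predicted by Dupree. We only require the charge-to-mass ratio of the ions to be at most 1/300 of that of the electrons, which is true of every ion. The instability is carried by an exact solution that leaves the stationary state at $t=-\infty$, with a field of order $t^{-2}$. The amplitude it reaches is bounded below locally uniformly in the stationary state, so it does not vanish at the linear threshold. The proof constructs an accelerating self-similar wave that traps both species, and corrects it by Fredholm theory in logarithmic time.

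## 1. Introduction

A basic question about a collisionless plasma is how far it can move away from a stationary state that is stable, or only weakly unstable. For a single species the accepted answer is the trapping scaling: a mode with small growth rate $\lambda$ saturates at a field of order $\lambda^2$ [1, 2]. Barré and Métivier [3] studied, for an attractive interaction, how weak collisions change this law. In all their regimes the amplitude is small near the threshold, and the bifurcation is continuous.

There have long been reasons to doubt this picture when the ions can move. Crawford and Jayaraman [4] found that the amplitude expansion becomes more singular, and proposed the scaling $\lambda^{5/2}$. Balmforth and Kerswell [5] found, by matched asymptotics and simulation, that the growth can continue beyond such levels. More radically, Dupree [6] argued that holes in phase space can grow by transferring momentum between electrons and ions, for arbitrarily small drifts between the two species. Growth below the linear threshold has been observed numerically [7, 8, 9]. It is compatible with the conservation laws: Gardner's stability argument [10] fails as soon as there is a current, and perturbations of negative energy then exist [11].

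We know of no proof of this instability, for any linearly stable drift. The nonlinear instability theorems we are aware of for this system start from a growing linear mode [12, 13]. Under Penrose's stability condition [14], Landau damping holds for perturbations that are small in very regular norms [15]. In weak norms, Lin and Zeng [16] showed that every homogeneous state is a limit of travelling waves and of linearly unstable states. This rules out damping, but it does not decide Lyapunov stability. Their result also applies to the Maxwellian at rest, which is Lyapunov stable.

We prove the following, for an explicit open class of stationary states that contains all pairs of Maxwellians with different mean velocities.

i) There is an exact solution, defined for all large negative times, which converges uniformly to the stationary state as $t\to-\infty$. Its field is asymptotically self-similar and of size $t^{-2}$.

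ii) The stationary state is therefore nonlinearly unstable, whether or not it is linearly stable.

iii) The field reached from arbitrarily small perturbations stays bounded below as the state crosses the linear threshold. In this sense there is no trapping scaling, nor any other power law, with mobile ions.

The physical mechanism is Dupree's. The description of a wave that changes speed while dragging its trapped particles goes back to the theories of capture into resonance [17] and of frequency sweeping [18]; see also [19] for the momentum balance of holes. Solving the Vlasov equation along characteristics from infinite time is an idea of Caglioti and Maffei [20].

Section 2 states the results and derives the equation for the self-similar wave. Section 3 solves this equation. Section 4 turns the wave into an exact solution. Section 5 discusses the limits of the result. Three lemmas on particle trajectories are proved in the appendices.

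## 2. Setting: the two-species Vlasov–Poisson equation

### 2.1 The equation

Let $F_1,F_2\ge0$ be the phase-space densities of electrons and ions, weighted by the absolute value of their charges. Let $E$ be the acceleration of an electron. For $x\in\mathbb R/L\mathbb Z$ and $v\in\mathbb R$,

$$
\partial_tF_j+v\partial_xF_j+\mu_jE\,\partial_vF_j=0,\qquad \partial_xE=\int(F_1-F_2)\,dv,\qquad\int E\,dx=0. \tag{1}
$$

Here $\mu_1=1$ and $\mu_2=-\mu$, where $\mu=Zm_e/m_i$. We assume throughout that $0<\mu\le1/300$. For actual ions $\mu\le 1/1836$.

A *stationary state* is a pair $f=(f_1(v),f_2(v))$ of nonnegative Schwartz functions with equal integrals. We use the Schwartz topology on these pairs, and write $\|g\|_N=\max_j\sup\langle v\rangle^N|g_j|$. Our hypothesis is:

**(H)** There is a compact interval $I$ on which $f_1'f_2'<0$, such that $r=-f_2'/f_1'$ is smaller than $\sqrt\mu/3$ at one end of $I$ and larger than $3\sqrt\mu$ at the other.

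This condition is open. It holds for two Maxwellians with arbitrary temperatures and different mean velocities, since $r$ goes from $0$ to $\infty$ between the two peaks. If the drift is small, such a state satisfies Penrose's condition at all wavelengths.

**Theorem 2.1.** *Let $L>0$ and let $f$ satisfy (H). There are $T,\eta>0$ and a continuous solution of (1) on $(-\infty,-T]$, with $E$ Lipschitz, such that for all $N$*

$$
\|F(t)-f\|_N\le \frac{C_N}{|t|},\qquad \frac{\eta}{t^2}\le\|E(t)\|_{L^2}\le\frac C{t^2}.
$$

*More precisely, there are $k\in\frac{2\pi}L\mathbb N$, $c\in I$, $\sigma\ne0$, $\nu>0$ and a nonzero $2\pi$-periodic $C^1$ function $\mathcal E$ such that*

$$
E(t,x)=t^{-2}\,\mathcal E\big(k(x-ct)+\sigma\log|t|\big)+O(|t|^{-2-\nu}).
$$

*The same $T$ and $\eta$ can be used for all stationary states in a neighborhood of $f$.*

Smooth, rapidly decaying, neutral data give global classical solutions of (1) [21]. For such data and $N\ge4$, define the amplitude accessible from $f$ by

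$$
\mathcal A_N(f)=\lim_{\epsilon\to0}\ \sup_{\|F(0)-f\|_N\le\epsilon}\ \sup_{t\ge0}\|E(t)\|_{L^2}.
$$

We call $f$ *Lyapunov stable* if $\sup_{t\ge0}\|F(t)-f\|_{L^1}\to0$ as $\|F(0)-f\|_N\to0$. This implies $\mathcal A_N(f)=0$.

**Corollary 2.2.** *If $f$ satisfies (H), there is $\eta_0>0$ such that $\mathcal A_N\ge\eta_0$ in a neighborhood of $f$, for every $N$. A pair of Maxwellians is Lyapunov stable if and only if its two mean velocities coincide.*

### 2.2 Qualitative analysis

This paragraph is heuristic and is not used in the proofs. Consider a wave with potential of amplitude $A$, whose speed has drifted from $c$ to $c+u$. Its trapping region, the *bucket*, has width $A^{1/2}$. It contains particles captured earlier, which still carry their original value of $f_j$. The bucket is thus a hole for the species with positive slope, and a clump for the other.

The Poisson equation gives $k^2A\sim f_1'(c)\,uA^{1/2}$, so $A\sim u^2$. The motion is self-similar when $u\sim|t|^{-1}$, and then $A\sim t^{-2}$.

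No external force is present, so the total mass of the hole and the clump must vanish. If $J_1,J_2$ are the areas of the two buckets, this reads

$$
f_1'(c)J_1+\mu^{-1}f_2'(c)J_2=0 .
$$

Since $J_2\sim\sqrt\mu\,J_1$, we need $r(c)\sim\sqrt\mu$. This is the origin of (H). With a single species, the balance cannot be met at a nonzero slope.

### 2.3 Self-similar fields

By the symmetry $(x,v,E)\to(-x,-v,-E)$ we may assume $f_1'>0$ on $I$. We look for solutions of period $2\pi/k$, with $k\in\frac{2\pi}L\mathbb N$ large. We multiply $t$ and $x$ by $k$ and divide $E$ by $k$. Then $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, and the right-hand side of the Poisson equation acquires the factor $\varepsilon=k^{-2}$.

We work in the frame moving at a speed $c\in I$, to be chosen. In the original frame, set

$$
a_j=f_j'(c),\qquad b=\mathrm{pv}\!\int\frac{f_1'+\mu f_2'}{v-c}\,dv .
$$

We denote by $\langle\cdot\rangle$ the mean over $\mathbb T$ and by $\Pi$ the removal of this mean. By $\partial_x^{-1}g$ we mean the primitive of $\Pi g$ with zero mean.

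Let $A=O(t^{-2})$ be an acceleration field, Lipschitz in $x$. Let $(X(s),V(s))$, $s\le t<0$, be the trajectory that ends at $(x,v)$ at time $t$. Its velocity at $-\infty$ is

$$
w(t,x,v)=v-\int_{-\infty}^tA(s,X(s))\,ds=v+O(|t|^{-1}).
$$

Given $E$, let $w_j$ correspond to $A=\mu_jE$. Then $F_j=f_j(w_j)$ solves the Vlasov equation. It remains to solve

$$
E=\mathcal F(E):=\varepsilon\,\partial_x^{-1}\int\big(f_1(w_1)-f_2(w_2)\big)\,dv. \tag{2}
$$

Let $\sigma>0$ and let $\Psi\in W^{2,\infty}(\mathbb T)$ have zero mean. Put

$$
y=x+\sigma\log|t|,\qquad P=|t|v,\qquad A^0=-t^{-2}\Psi'(y).
$$

In the time $\tau=-\log|t|$, the trajectories of $A^0$ follow the autonomous field

$$
\mathbf u(y,P)=\big(P-\sigma,\ -\Psi'(y)-P\big).
$$

Their velocity at $-\infty$ is $w^0=|t|^{-1}W(y,P)$, where

$$
W=P-\Gamma,\qquad\Gamma=-\int_{-\infty}^0\mathrm e^{\tau}\Psi'(y(\tau))\,d\tau. \tag{3}
$$

The function $\Gamma$ is bounded and continuous. The next lemma is proved in Appendix A.

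**Lemma 2.3.** *i) As $|P|\to\infty$, $\Gamma=-\Psi(y)/P+O(P^{-2})$.*

*ii) Let $\Psi\in C^2$ and $A=A^0+e$, where $e$ is $C^1$, has zero mean, and satisfies $|e|+|t\partial_te|\le C|t|^{-2-\nu'}$ for $t\le-1$, with $\nu'>0$. Put $m=P^{-2}+|t|^{-\nu'}|P|^{-1}$, or $m=P^{-2}$ if $e=0$. There is $R_0$ such that $w$ is $C^1$ for $|P|\ge R_0$, and there, uniformly in $s\le t$,*

$$
V(s)=v(1+O(P^{-2})),\qquad\partial_vX(s)=(s-t)(1+O(m)),
$$
$$
\partial_vw=1+O(m),\qquad\partial_xw=O(t^{-2}|v|^{-1}).
$$

By i), $\mathcal R[\Psi](y)=\mathrm{pv}\!\int\Gamma\,dP$ is well defined. By dominated convergence it is continuous in $(y,\sigma,\Psi)$, for $C^1$ convergence in bounded sets of $W^{2,\infty}$.

Let $g$ be a Schwartz function. Write $\Gamma=-\Psi\mathbf 1_{|P|\ge1}/P+\Gamma_1$, so that $\Gamma_1=O(\langle P\rangle^{-2})$ and $\int\Gamma_1dP=\mathcal R[\Psi]$. Since $\int|w^0-v|^2dv=O(|t|^{-3})$, Taylor's formula gives

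$$
\int\big(g(w^0)-g(v)\big)dv=t^{-2}\Big(\Psi\ \mathrm{pv}\!\!\int\frac{g'}v\,dv-g'(0)\,\mathcal R[\Psi]\Big)(y)+O(|t|^{-5/2}). \tag{4}
$$

Hence $E^0=-t^{-2}\Phi'(y)$ solves (2) at leading order if

$$
\Phi''=\varepsilon\,\Pi\big(a_1\mathcal R[\Phi]-a_2\mathcal R[-\mu\Phi]\big)-\varepsilon b\,\Phi. \tag{5}
$$

## 3. The self-similar wave

### 3.1 The adiabatic limit

We solve (5) in a regime where trapped particles oscillate many times while the wave grows. Given $\alpha,\delta>0$, put

$$
\beta=\alpha\delta,\qquad\sigma=\frac1{\alpha\delta^2},\qquad\Psi=\frac{\psi}{\beta^2},\qquad P=\sigma+\frac p\beta,\qquad h=\frac\Gamma\sigma .
$$

After dividing the time $\tau$ by $\beta$, the trajectories and (3) become

$$
\dot y=p,\qquad\dot p=-\psi'(y)-\alpha-\beta p,\qquad h=-\delta\int_{-\infty}^0\mathrm e^{\beta\tau}\psi'(y(\tau))\,d\tau. \tag{6}
$$

Define

$$
N[\psi]=\mathrm{pv}\!\int h\,dp,\qquad M[\psi]=-\frac1\alpha\int\psi'N[\psi]\,dy .
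$$

With $\Phi=U/\beta^2$, equation (5) reads

$$
U''=\frac\varepsilon\delta\,\Pi\big(a_1N[U]-a_2N[-\mu U]\big)-\varepsilon b\,U. \tag{7}
$$

Call a set of zero-mean potentials *regular* if it is bounded in $W^{2,\infty}$, closed in $C^1$, and there are $c_0,d_0>0$ such that every member satisfies:

- $|\psi''|\ge c_0$, with constant sign, on each of the intervals $|y|\le d_0$ and $|y-\pi|\le d_0$;
- $|\psi'|\ge c_0$ elsewhere.

For such $\psi$ and small $\alpha\ge0$, the Hamiltonian $H=p^2/2+\psi+\alpha y$ has one center and one saddle per period. The closed orbits around the center fill a bucket $\mathcal O$, of area $J_*$. For a point of $\mathcal O$, let $J$ be the area enclosed by its orbit. Put

$$
\rho_\alpha[\psi](y)=\int\mathbf 1_{\mathcal O}\,(1-J/J_*)\,dp .
$$

The integrand is continuous in $(y,p,\alpha,\psi)$, including at $\alpha=0$. The function $\rho_\alpha$ depends only on $\psi+\alpha y$ across the bucket, and vanishes at both ends. Therefore

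$$
\int\rho_\alpha\,dy=J_*/2,\qquad\int(\psi'+\alpha)\rho_\alpha\,dy=0 .
$$

**Lemma 3.1.** *For fixed small $\alpha>0$, $\Pi N[\psi]\to\Pi\rho_\alpha[\psi]$ as $\delta\to0$, uniformly in $y$ and in $\psi$ in a regular set.*

The proof is in Appendix B. Let $D=\max\psi-\psi$ and $n[\psi]=\rho_0/\langle\rho_0\rangle$. At $\alpha=0$ we have $\langle\rho_0\rangle=J_*/4\pi=\langle\sqrt{2D}\rangle$. Letting first $\delta\to0$ and then $\alpha\to0$, we obtain, uniformly on regular sets,

$$
M[\psi]\to2\pi\langle\sqrt{2D}\rangle,\qquad\frac{2\pi\,\Pi N[\psi]}{M[\psi]}\to n[\psi]-1. \tag{8}
$$

The function $n[\psi]$ does not change when $\psi$ is multiplied by a positive constant. To describe it, let $\mathfrak h(d)=1-J/J_*$ on the level $H=\max\psi-d$. This function increases from $0$ to $1$, and

$$
\rho_0=\int_{p^2<2D}\mathfrak h(D-p^2/2)\,dp=\sqrt{2D}\int_{-1}^1\mathfrak h\big(D(1-u^2)\big)\,du .
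$$

Consequently,

$$
n/\sqrt D\ \text{ is a nondecreasing function of }D,\qquad n\le2\sqrt D/\langle\sqrt D\rangle. \tag{9}
$$

Moreover, $J_*\mathfrak h'(d)$ is the period of the orbit, which is $O(1+|\log d|)$ because the critical points are nondegenerate. So $d\rho_0/dD$ is bounded, and on a regular set

$$
|n[\psi](y)-n[\psi](y')|\le C|\psi(y)-\psi(y')|. \tag{10}
$$

### 3.2 An invariant set for the limit problem

Let $\mathcal C$ be the set of even zero-mean potentials such that $U'=g_1-\mu g_2$ on $[0,\pi]$, where $g_1,g_2$ are concave, vanish at $0$ and $\pi$, and satisfy

$$
|g_1'|\le5,\qquad|g_2'|\le5,\qquad g_1(\pi/2)\ge\pi/60. \tag{11}
$$

This set is nonempty, convex, and compact in $C^1$.

**Lemma 3.2.** *The set $\mathcal C$ is regular. For $U\in\mathcal C$, the functions*

$$
\tilde g_1(y)=\int_0^y(n[U]-1),\qquad\tilde g_2(y)=\int_0^y(1-n[-U])
$$

*are concave, vanish at $0$ and $\pi$, and satisfy (11) with strict inequalities. The ratio of the values of $\langle\sqrt D\rangle$ for $U$ and for $-U$ lies in $[8^{-1/2},8^{1/2}]$.*

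**Proof.** Let $d(y)=\min(y,\pi-y)$. We have $g_1\ge d/30$ and $0\le\mu g_2\le d/60$, hence

$$
g_1/2\le U'\le g_1 .
$$

For small $y$, concavity gives $g_1'(y)\ge(\pi/60-5y)/(\pi/2)$. Thus $U''\ge1/120$ near $0$, and similarly $U''\le-1/120$ near $\pi$. So $\mathcal C$ is regular.

A nonnegative concave function on an interval has at least a fraction $\theta^2$ of its integral on an end segment of relative length $\theta$. For $U'$ the fraction is therefore at least $\theta^2/2$. Applied to $D(y)=\int_y^\pi U'$, this gives

$$
D(y)\ge\tfrac12(1-y/\pi)^2D(0),\qquad D(y+\pi/2)\le\tfrac78D(y)\quad\text{for }y\le\pi/2.
$$

The first bound gives $\langle\sqrt D\rangle\ge\sqrt{D(0)/8}$, and the same holds for $-U$ by symmetry. This proves the statement on the ratio. By (9), it also gives $0\le n[\pm U]\le2\sqrt8<6$.

The second bound and (9) give $n[U](y+\pi/2)\le\sqrt{7/8}\,n[U](y)$. Since $\sqrt{7/8}<29/31$, we get $\int_0^{\pi/2}n[U]>31\pi/60$, that is, $\tilde g_1(\pi/2)>\pi/60$.

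Finally, on $[0,\pi]$ the function $n[U]$ decreases, $n[-U]$ increases, and both have mean one. ∎

### 3.3 Existence of the wave

**Proposition 3.3.** *Assume (H). For all small $\varepsilon$ there are $c\in I$, $\sigma>0$ and a nonzero zero-mean $\Phi\in C^2(\mathbb T)$ solving (5). For $\Psi=\Phi$ and $\Psi=-\mu\Phi$, the rest points of $\mathbf u$ are nondegenerate.*

**Proof.** We apply Schauder's theorem to the triple $(U,\delta,c)$. Write $U=U_e+U_o$ for the even and odd parts.

*The set.* Choose $\eta_1$ so small that the zero-mean potentials whose second derivative is within $2\eta_1$, in $L^\infty$, of that of an element of $\mathcal C$ form a regular set. By continuity we may also require, on this set:

- the ratio in Lemma 3.2 stays in a compact subset of $(1/3,3)$;
- for even $U$, the functions $\tilde g_1,\tilde g_2$ satisfy (11). They are still concave, because such a $U$ increases on $[0,\pi]$.

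Let $C_1$ be such that, by (10), the odd part of $n[U]+\mu n[-U]$ is bounded pointwise by $C_1|U_o|$. Put $\ell^2=2C_1+2$.

Let $\mathcal S$ be the set of triples such that $c\in I$, $\delta\in[\varepsilon/C_2,C_2\varepsilon]$, $U$ has zero mean, $U_e''$ is within $\eta_1$ of the second derivative of an element of $\mathcal C$, and

$$
|U_o(y)|\le\eta_2\mathrm e^{\ell y}\ \text{ on }[0,\pi],\qquad\|U_o''\|_\infty\le\ell^2\eta_2\mathrm e^{\ell\pi}.
$$

We take $C_2$ large, then $\eta_2$ small, then $\alpha$ small, and finally $\varepsilon$ small. The set $\mathcal S$ is convex, and compact when $U$ carries the $C^1$ topology.

*The map.* Define

$$
S=2\pi\,\Pi\Big(\frac{N[U]}{M[U]}+\mu\frac{N[-\mu U]}{M[-\mu U]}\Big)-\varepsilon b(c)U,\qquad r_*=\mu\frac{M[U]}{M[-\mu U]} .
$$

By the definition of $M$,

$$
\int U'S\,dy=2\pi(-\alpha+\alpha)=0. \tag{12}
$$

Let $\tilde U_e$ be the zero-mean periodic solution of $\tilde U_e''=S_e$. On $[-\pi,\pi]$ put

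$$
Y(y)=\int_0^y(y-y')S_o(y')\,dy',\qquad\tilde U_o(y)=Y(y)-Y(\pi)\frac{\sinh\ell y}{\sinh\ell\pi}.
$$

This function is odd and vanishes at $\pm\pi$, so it belongs to $W^{2,\infty}(\mathbb T)$.

Put $\tilde\delta=\varepsilon f_1'(c)M[U]/2\pi$. Let $\tilde c$ be the point of $I$ nearest to $c\pm(r_*-r(c))$, with the plus sign if $r$ is smaller at the left end of $I$. The map $(U,\delta,c)\mapsto(\tilde U,\tilde\delta,\tilde c)$ is continuous.

*Invariance.* By (8), $\tilde\delta$ is in the required range and $r_*\in(\sqrt\mu/3,3\sqrt\mu)$. Also by (8), $S$ is as close as we wish to $n[U]-1+\mu(n[-U]-1)$.

For small $\eta_2$, $n[\pm U]$ is uniformly close to $n[\pm U_e]$. So $S_e$ is within $\eta_1$ of $\tilde g_1'-\mu\tilde g_2'$, computed for $U_e$. This is the condition on $\tilde U_e$.

For the odd part, on $[0,\pi]$,

$$
|S_o|\le C_1|U_o|+\eta_2\le\tfrac12\ell^2\eta_2\mathrm e^{\ell y},\qquad\text{hence}\qquad|Y|\le\tfrac12\eta_2\mathrm e^{\ell y}.
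$$

Since $\sinh\ell y/\sinh\ell\pi\le\mathrm e^{\ell(y-\pi)}$, both conditions on $\tilde U_o$ follow. Thus the map has a fixed point.

*The fixed point solves (7).* We have $U''=S-s_0\sinh\ell y$ on $(-\pi,\pi)$, for some constant $s_0$. Multiplying by $U'$ and using (12) gives $s_0\int_{-\pi}^{\pi} U_e'\sinh\ell y\,dy=0$. The integral is positive, so $s_0=0$ and $U\in C^2$.

By (H), $c$ cannot be an end of $I$, so $r(c)=r_*$. Together with $\tilde\delta=\delta$, this gives

$$
\frac{\varepsilon a_1}\delta=\frac{2\pi}{M[U]},\qquad-\frac{\varepsilon a_2}\delta=\frac{2\pi\mu}{M[-\mu U]} .
$$

So $U''=S$ is exactly (7).

The rest points of $\mathbf u$ are given by $p=0$ and $\psi'=-\alpha$. For small $\alpha$ they lie where $|\psi''|\ge c_0$. ∎

**Remark.** The choices of $\alpha$, $\varepsilon$ and $\mathcal S$ are valid for all stationary states near $f$.

### 3.4 Regularity

We need some control of the gradient of $W$ across the separatrix. The following is proved in Appendix C.

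**Lemma 3.4.** *For the wave of Proposition 3.3 and for each species, $W\in W^{1,q}_{\rm loc}(\mathbb T\times\mathbb R)$ for some $q\in(1,2)$.*

## 4. Nonlinear analysis

### 4.1 Preliminary remarks

We now solve (2) in the form $E=E^0+e$, that is,

$$
e=\mathcal N(e):=\mathcal F(E^0+e)-E^0 .
$$

The wave is not a small perturbation in self-similar variables, and we know nothing about its stability. We will only use that the linearization of $\mathcal N$ is a convolution in $\log|t|$, equal to a small operator plus one with compact symbol.

Fix $\kappa\in(\frac12,\frac32-\frac1q)$, and let $\mathcal X$ be the space of zero-mean functions in $H^\kappa(\mathbb T)$. The embedding $\mathcal X\to C^0$ and the operator $\partial_x^{-1}:L^q\to\mathcal X$ are compact. Let

$$
\mathcal D=t\partial_t-\sigma\partial_x+2,\qquad\text{so that}\qquad\mathcal DE^0=0 .
$$

The exponent $\nu\in(0,1/2)$ will be chosen in Section 4.4. Put $\Lambda=2+\|\Phi''\|_\infty$ and $\nu'=\nu/2\Lambda$. For $T\ge2$, let $\mathcal B_T$ be the set of Lipschitz zero-mean fields on $(-\infty,-T]\times\mathbb T$ such that

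$$
\|e(t)\|_{\mathcal X}\le|t|^{-2-\nu},\qquad|\partial_xe|+|\mathcal De|\le|t|^{-2-\nu'}. \tag{13}
$$

It is convex, and compact for locally uniform convergence. By dominated convergence, $e\mapsto\mathcal N(e)(t)\in\mathcal X$ is continuous on it.

The $C^1$ fields are dense in $\mathcal B_T$: mollify $t^2e$ in the variables $(\log|t|,y)$, using only earlier times. So it suffices to prove the estimates below for $C^1$ fields, to which Lemma 2.3 applies.

We write $o(1)$ for a quantity that tends to zero as $t\to-\infty$, uniformly in $e\in\mathcal B_T$. Constants $C_*$ depend only on $f$ and $I$, and not on $\varepsilon$ or on the wave.

### 4.2 Fast and resonant particles

Fix a species and drop its index from $f_j$ and $w_j$. Trajectories $(X,V)$ are those of $A=\mu_j(E^0+e)$. Let $\chi$ be an even smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_R=\chi(P/R)$ and $\bar\chi_R=1-\chi_R$. For a weight $\omega(P)$, define

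$$
\mathcal I^\omega_B(t,s)\varphi(x)=\int\omega\ \varphi(X(s))\,B(s,X(s),V(s))\,dv,
$$
$$
\mathcal J^\omega_g(t,s)\varphi(x)=\int\omega\ \varphi(x-v(t-s))\,g'(v)\,dv .
$$

By Lemma 3.4 and the conservation of area, the chain rule applies to $g(w^0)$ along almost every trajectory. Its derivative there is $\mu_je\,\partial_v[g(w^0)]$. Hence, for Schwartz $g$,

$$
\int\omega\,\big(g(w)-g(w^0)\big)\,dv=-\mu_j\int_{-\infty}^t\mathcal I^\omega_B(t,s)\,e(s)\,ds,\qquad B=\partial_v[g(w^0)]. \tag{14}
$$

The operator $\mathcal J^\omega_g(t,s)$ multiplies the $n$-th Fourier coefficient by $\widehat{\omega g'}(n(t-s))$. For $\omega=1$ or $\bar\chi_R$, the $L^1$ norm of $\widehat{\omega g'}$ is bounded independently of $R$ and $t$. Integration in $s$ therefore gains a factor $|n|^{-1}$. For zero-mean $\varphi(s)$ we get

$$
\Big\|\int_{-\infty}^t\mathcal J^\omega_g\varphi\,ds\Big\|_\infty\le C\sup_{s\le t}\|\varphi(s)\|_{\mathcal X},\qquad\Big\|\partial_x^{-1}\!\int_{-\infty}^t\mathcal J^\omega_f\varphi\,ds\Big\|_\infty\le C_*\sup_{s\le t}\|\varphi(s)\|_\infty. \tag{15}
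$$

The next lemma says that fast particles respond like free ones. It uses the straightening of trajectories of Bardos and Degond [22].

**Lemma 4.1.** *Let $g$ be a Schwartz function, and let $B=\partial_v[g(w)]$ or $B=\partial_v[g(w^0)]$. For large $R$,*

$$
\big\|(\mathcal I_B^{\bar\chi_R}-\mathcal J_g^{\bar\chi_R})(t,s)\varphi\big\|_\infty\le C|t|^{-1}\big(R^{-1}+|t|^{-\nu'}\log|t|\big)\|\varphi\|_\infty ,
$$

*with $C$ independent of $R$ and $s$. If $e=0$, the same holds without the logarithmic term for $g(v)=v$ and the weight $\chi_{R'}-\chi_R$, uniformly in $R'>R$.*

**Proof.** For $|P|\ge R/2$, let $u=(x-X(s))/(t-s)$. By Lemma 2.3,

$$
u=v(1+O(P^{-2})),\qquad\partial_vu=1+O(m).
$$

The same lemma at time $s$ gives $B(s,X,V)=g'(u)+O(m\langle v\rangle^{-2})$. Therefore

$$
\bar\chi_R(|t|v)\,B=\bar\chi_R(|t|u)\,g'(u)\,\partial_vu+O(m\langle v\rangle^{-2}).
$$

After the change of variable $v\to u$, the first term gives exactly $\mathcal J_g^{\bar\chi_R}\varphi$. Integrating the error over $|P|\ge R/2$ gives the bound. In the last case the error is $O(P^{-2})$, which is integrable. ∎

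For the other particles we *zoom at time $t$*. This means that we divide times by $|t|$, multiply velocities by $|t|$, and shift $x$ by $\sigma\log|t|$. The zoom sends $t$ to $-1$ and leaves $E^0$ and $w^0$ unchanged. It turns $e$ into a field bounded by $C|t|^{-\nu}s^{-2}$.

**Lemma 4.2.** *i) Everywhere, $|w-w^0|\le C|t|^{-1-2\nu'}$.*

*ii) Let $\Xi_n,\Xi$ be area-preserving homeomorphisms of $\mathbb T\times\mathbb R$ that change $v$ by at most $C$, with $\Xi_n^{-1}\to\Xi^{-1}$ locally uniformly. Let $B_n\to B$ weakly in $L^q_{\rm loc}$. Then the operators*

$$
\varphi\mapsto\partial_x^{-1}\int\chi(v/R)\,(\varphi B_n)\circ\Xi_n\,dv
$$

*are compact on $\mathcal X$, have norm at most $C_R\|B_n\|_{L^q(|v|\le2R+C)}$, and converge in norm to the operator defined by $\Xi$ and $B$.*

**Proof.** i) Zoom at time $t$, and put $\epsilon=|t|^{-\nu}$. The distance $d=|X-X^0|+|s||V-V^0|$ between perturbed and unperturbed trajectories satisfies $|\dot d|\le(\Lambda d+C\epsilon)/|s|$. So $d\le C\epsilon|s|^\Lambda$. Velocities change by at most $C/|s|$ before time $s$, hence

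$$
|w-w^0|\le C\epsilon|s|^{\Lambda-1}+C/|s|.
$$

Take $|s|=\epsilon^{-1/\Lambda}$ and undo the zoom.

ii) By Hölder's inequality, the integral is a bounded operator from $C^0$ to $L^q$, with the stated bound. Suppose $\varphi_n\to\varphi$ uniformly. Testing against a continuous function and changing variables by $\Xi_n$, we see that the integrals converge weakly in $L^q$. The compactness of $\mathcal X\to C^0$ and of $\partial_x^{-1}:L^q\to\mathcal X$ turns this into convergence in norm. ∎

### 4.3 Two estimates on $\mathcal N$

The first estimate recovers the Lipschitz bound in (13).

**Proposition 4.3.** *For $e\in\mathcal B_T$,*

$$
|\partial_x\mathcal N(e)|+|\mathcal D\mathcal N(e)|\le(C_*\varepsilon+o(1))\,|t|^{-2-\nu'}.
$$

**Proof.** Put $\mathsf S=t\partial_t-\sigma\partial_x-v\partial_v$ and $\tilde f=f-vf'$. For any weight $\omega(P)$,

$$
\mathcal D\!\int\omega\,G\,dv=\int\omega\,(\mathsf S+1)G\,dv,\qquad(\mathsf S+1)f(w)=\tilde f(w)+f'(w)(\mathsf S+1)w. \tag{16}
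$$

Also $(\mathsf S+1)v=(\mathsf S+1)w^0=0$.

*The term $\mathcal N(0)$.* By (4) and (5), $\partial_x\mathcal N(0)=O(|t|^{-5/2})$. By (16), $\mathcal D\mathcal N(0)$ is given by the integrals $\int(\tilde f(w^0)-\tilde f)\,dv$. Since $\tilde f'=-vf''$, the leading term in (4) vanishes for $g=\tilde f$. So $\mathcal D\mathcal N(0)=O(|t|^{-5/2})$ as well.

It remains to treat $\Delta=f(w)-f(w^0)$. We split it with $\chi_R$ and $\bar\chi_R$.

*Resonant part.* By Lemma 4.2 i), $\int\chi_R\Delta\,dv=O_R(|t|^{-2-2\nu'})$. For the time derivative we use

$$
\partial_t\Delta+v\partial_x\Delta+\partial_v\big[A\Delta+\mu_je\,(f(w^0)-f(0))\big]=0 .
$$

On the support of $\chi_R$, both $v$ and $f(w^0)-f(0)$ are $O_R(|t|^{-1})$. Integrating against $\chi_R$ gives

$$
\partial_t\partial_x^{-1}\int\chi_R\Delta\,dv=O_R(|t|^{-3-2\nu'}).
$$

So the resonant part contributes $O_R(|t|^{-2-2\nu'})$ to both quantities.

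*Fast part.* By (14), (15) and Lemma 4.1,

$$
\int\bar\chi_R\big(g(w)-g(w^0)\big)\,dv=O(|t|^{-2-\nu})\qquad\text{for }g=f\text{ and }g=\tilde f. \tag{17}
$$

This settles $\partial_x\mathcal N(e)$. For $\mathcal D\mathcal N(e)$, by (16), only the term $f'(w)(\mathsf S+1)w$ is left.

The transport operator $\mathcal T=\partial_t+v\partial_x+A\partial_v$ satisfies $[\mathcal T,\mathsf S]=\mathcal T-(\mathcal DA)\partial_v$. Hence

$$
\mathcal T(\mathsf S+1)w=-\mu_j(\mathcal De)\,\partial_vw .
$$

Along a fast trajectory,

$$
(\mathsf S+1)w=w-(sV+\sigma)\partial_xw-(sA+V)\partial_vw ,
$$

and this tends to zero as $s\to-\infty$ by Lemma 2.3. Thus

$$
\int\bar\chi_Rf'(w)(\mathsf S+1)w\,dv=-\mu_j\int_{-\infty}^t\mathcal I^{\bar\chi_R}_{\partial_v[f(w)]}(t,s)\,\mathcal De(s)\,ds .
$$

By Lemma 4.1 and (15), this contributes at most $(C_*\varepsilon+C/R+o(1))|t|^{-2-\nu'}$. Since $R$ is arbitrary, the result follows. ∎

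We now identify the linearization. Let $\mathcal L_0$ be the Fourier multiplier in $x$ with symbol

$$
-\frac\varepsilon{in}\sum_j|\mu_j|\int_0^\infty\widehat{f_j'}(n\tau)\,d\tau,\qquad n\ne0 .
$$

The symbol is bounded by $C_*\varepsilon n^{-2}$, so $\mathcal L_0$ has norm at most $C_*\varepsilon$ on $\mathcal X$ and on $L^\infty$.

For $\theta\ge1$, using the unperturbed trajectories and $g(v)=v$, set

$$
K_R(\theta)=-\varepsilon\sum_j|\mu_j|a_j\,\partial_x^{-1}\big(\mathcal I^{\chi_R}_{\partial_vw_j^0}-\mathcal J^{\chi_R}_g\big)(-1,-\theta).
$$

We have $\partial_vw^0(-\theta,x,v)=(\partial_PW)(x+\sigma\log\theta,\theta v)$. By Lemmas 3.4 and 2.3, this is bounded in $L^q_{\rm loc}$ uniformly in $\theta$. It is also weakly continuous in $\theta$.

By Lemma 4.2 ii), $K_R(\theta)$ is then a bounded, norm-continuous family of compact operators on $\mathcal X$. By the last part of Lemma 4.1, it converges as $R\to\infty$ to a family $K(\theta)$ with the same properties, and $\|K-K_R\|\le C/R$.

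With the shift $\Sigma_t\varphi(x)=\varphi(x+\sigma\log|t|)$, define

$$
\mathcal L_1e(t)=\int_1^\infty\Sigma_tK(\theta)\Sigma_t^{-1}e(\theta t)\,d\theta .
$$

Neither $\mathcal L_0$ nor $\mathcal L_1$ depends on $\nu$.

**Proposition 4.4.** *For $e\in\mathcal B_T$,*

$$
\|(\mathcal N(e)-\mathcal L_0e-\mathcal L_1e)(t)\|_{\mathcal X}=o(1)\,|t|^{-2-\nu}.
$$

**Proof.** We know that $\|\mathcal N(0)\|_{\mathcal X}=O(|t|^{-5/2})$. By (14), with $B_j=\partial_v[f_j(w_j^0)]$,

$$
\mathcal N(e)-\mathcal N(0)=-\varepsilon\sum_j|\mu_j|\,\partial_x^{-1}\int_{-\infty}^t\mathcal I^1_{B_j}(t,s)e(s)\,ds .
$$

We decompose

$$
\mathcal I^1=\mathcal J^1+(\mathcal I^{\bar\chi_R}-\mathcal J^{\bar\chi_R})+(\mathcal I^{\chi_R}-\mathcal J^{\chi_R}).
$$

In the first term, replacing $e(s)$ by $e(t)$ gives $\mathcal L_0e$. The error is $O(|t|^{-3})$, because $|\partial_te|\le C|t|^{-3}$ and $\widehat{f_j'}$ decays rapidly.

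The second term contributes at most $(C/R+o(1))|t|^{-2-\nu}$, by Lemma 4.1.

In the third term, put $s=\theta t$ and zoom at time $t$. Take any sequence $t_n\to-\infty$ and any fields $e_n\in\mathcal B_T$. For fixed $\theta$, the zoomed flows converge to the unperturbed flow. The zoomed coefficients $f_j'(w_j^0/|t_n|)\,\partial_vw_j^0$ converge to $a_j\partial_vw_j^0$ in $L^q_{\rm loc}$.

By Lemma 4.2 ii), the zoomed kernel converges in norm to $K_R(\theta)$, and it is bounded uniformly in $\theta$. Since $\|e_n(\theta t_n)\|_{\mathcal X}\le(\theta|t_n|)^{-2-\nu}$, dominated convergence applies. So the third term differs from $\mathcal L_1e$ by at most $(C/R+o(1))|t|^{-2-\nu}$. Again $R$ is arbitrary. ∎

### 4.4 Proof of Theorem 2.1

Fix $k$ so large that Proposition 3.3 applies and $C_*\varepsilon$ is small.

*Inversion.* We use the theorem of Bochner and Phillips [23]. Let $\mathfrak A$ be a Banach algebra with unit, and let $\mathsf k\in L^1(\mathbb R;\mathfrak A)$. If $1-\hat{\mathsf k}(\xi)$ is invertible for every real $\xi$, then $\delta_0-\mathsf k$ has a convolution inverse of the form $\delta_0+\mathsf k'$, with $\mathsf k'\in L^1(\mathbb R;\mathfrak A)$.

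On the unknown $t^2\Sigma_t^{-1}e(t)$, the operator $\mathcal L_1$ is a convolution in $\log|t|$. Its symbol is

$$
\hat K(z)=\int_1^\infty\theta^{-2-z}K(\theta)\Sigma_\theta\,d\theta .
$$

It is compact and holomorphic for $\operatorname{Re}z>-1$, and it tends to zero as $\operatorname{Re}z\to+\infty$. By the analytic Fredholm theorem, $1-\mathcal L_0-\hat K(z)$ is invertible outside a discrete set. Choose $\nu\in(0,1/2)$ such that the line $\operatorname{Re}z=\nu$ avoids this set.

Let $\mathcal Y$ be the space of measurable $\mathcal X$-valued functions on $t<0$, with norm $\sup|t|^{2+\nu}\|e(t)\|_{\mathcal X}$. The theorem quoted above, applied after factoring out $1-\mathcal L_0$, shows that $1-\mathcal L_0-\mathcal L_1$ is invertible on $\mathcal Y$.

The kernel $K(\theta)\Sigma_\theta$ is norm-continuous and compact-valued. We can therefore approximate it in $L^1(\theta^{-2-\nu}d\theta)$ by a smooth kernel, compactly supported in $(1,\infty)$, whose range consists of trigonometric polynomials of bounded degree. This gives an operator $\mathcal L_1^\flat$ such that $\mathcal L^\flat=\mathcal L_0+\mathcal L_1^\flat$ satisfies

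$$
\|(1-\mathcal L^\flat)^{-1}\|_{\mathcal Y}\,\|\mathcal L_1-\mathcal L_1^\flat\|_{\mathcal Y}\le\tfrac14,\qquad|\partial_x\mathcal L_1^\flat e|+|\mathcal D\mathcal L_1^\flat e|\le C|t|^{-2-\nu}\|e\|_{\mathcal Y}. \tag{18}
$$

The inverse of $1-\mathcal L^\flat$ is $(1-\mathcal L_0)^{-1}$ plus a convolution with an integrable kernel.

*Fixed point.* For $e\in\mathcal B_T$, let $\tilde e$ be the restriction to $t\le-T$ of

$$
(1-\mathcal L^\flat)^{-1}\big[\mathbf 1_{t\le-T}\,(\mathcal N(e)-\mathcal L^\flat e)\big].
$$

By Proposition 4.4 and (18), $\tilde e$ satisfies the first bound in (13) if $T$ is large. The value of $\mathcal L^\flat e$ at time $t$ involves only times $s\le t$. So for $t\le-T$,

$$
(1-\mathcal L_0)\tilde e=\mathcal N(e)-\mathcal L_0e+\mathcal L_1^\flat(\tilde e-e). \tag{19}
$$

The operator $\mathcal L_0$ commutes with $\partial_x$ and $\mathcal D$. Proposition 4.3 and (18) then give

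$$
|\partial_x\tilde e|+|\mathcal D\tilde e|\le(C_*\varepsilon+o(1))\,|t|^{-2-\nu'} .
$$

Thus $\tilde e\in\mathcal B_T$ for large $T$. The map $e\mapsto\tilde e$ is continuous, by dominated convergence and equicontinuity. The Schauder–Tychonoff theorem provides a fixed point, and (19) becomes $e=\mathcal N(e)$.

*The solution.* The field $E=E^0+e$ solves (2). Since $|w_j-v|\le C/|t|$, we have $\|F(t)-f\|_N\le C_N/|t|$.

The mass of $F_j$ is conserved, so it equals its limit at $-\infty$, which is the mass of $f_j$. The charge density therefore has zero mean, and (2) is the Poisson equation. The bounds on $E$ follow from $\Phi\neq0$ and (13), after increasing $T$. Undoing the changes of units and frame gives the stated form of $E$.

*Uniformity.* It suffices to show that every sequence $f^n\to f$ has a subsequence along which $T$ and $\eta$ can be kept fixed.

By the remark after Proposition 3.3, we may use the same $\varepsilon$ and $\alpha$ for all large $n$. The triples $(U_n,\delta_n,c_n)$ then lie in the compact set $\mathcal S$. Extract a convergent subsequence. Its limit is a wave for $f$.

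The constants in Lemmas 2.3 and 3.4 depend only on $\sigma$, on the $C^2$ bound for $\Phi$, and on the nondegeneracy of the rest points. They are uniform in $n$, and so is Proposition 4.3. The functions $W_n$ converge locally uniformly, hence weakly in $W^{1,q}_{\rm loc}$.

Lemma 4.2 ii) and the bound $\|K-K_R\|\le C/R$ now show that the kernels $K(\theta)\Sigma_\theta$ converge in norm, boundedly in $\theta$. The multipliers $\mathcal L_0$ converge too. So for large $n$, (18) holds with the exponent $\nu$ and the smooth kernel chosen for the limit.

Finally, the sequence argument in Proposition 4.4 applies unchanged when the wave varies along this sequence. Its $o(1)$ is therefore small as soon as both $n$ and $|t|$ are large. One value of $T$, and then one value of $\eta$, works for all large $n$. ∎

### 4.5 Proof of Corollary 2.2

Let $F$ be the solution of Theorem 2.1, and take $t_0$ very negative. Let $\tilde F$ be the solution whose datum at $t_0$ is a mollification of $F(t_0)$ in $(x,v)$. This datum is smooth, nonnegative, neutral, and as close as we wish to $F(t_0)$ in $\|\cdot\|_N$.

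Both fields are bounded in terms of the total mass. So on $[t_0,-T]$ both densities are bounded, uniformly in the mollification. Using the trajectories issued from time $t_0$, put

$$
d(t)=\sum_j\iint\big(|X_j-\tilde X_j|+|V_j-\tilde V_j|\big)F_j(t_0)\,dx\,dv,\qquad d_0=\|F(t_0)-\tilde F(t_0)\|_{L^1}.
$$

The kernel of $\partial_x^{-1}$ has bounded variation, so $\|E-\tilde E\|_{L^1}\le C(d+d_0)$. The bounds on the densities give $\dot d\le Cd+C\|E-\tilde E\|_{L^1}$. By Gronwall's lemma, $\tilde E(-T)\to E(-T)$ in $L^1$ as the mollification is removed, hence also in $L^2$.

Letting $t_0\to-\infty$ gives $\mathcal A_N(f)\ge\eta/T^2$. This bound is locally uniform in $f$.

It remains to consider two Maxwellians with the same mean velocity, and variances $\theta_j$. Here the classical argument applies. The free energy

$$
\sum_j\frac{\theta_j}{|\mu_j|}\iint\Big(F_j\log\frac{F_j}{f_j}-F_j+f_j\Big)dx\,dv+\frac12\int E^2dx
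$$

is conserved, and tends to zero with $\|F(0)-f\|_4$. It controls $\|F-f\|_{L^1}$ by the Csiszár–Kullback inequality. ∎

## 5. Conclusion and conjectures

1. Along a family of drifting Maxwellians, the linear growth rate vanishes at the threshold, while $\mathcal A_N$ stays bounded below on both sides. Lyapunov stability is lost at zero current, and not at Penrose's threshold.

2. The constant $\eta_0$ is not explicit, and it may be small. The theorem does not describe the solution launched along the linear eigenmode, which is the object of the expansions in [4, 5]. It shows that no bound vanishing with $\lambda$ can hold for all small perturbations.

3. Our perturbations are smooth, but they are small only in weighted supremum norms. Some restriction of this kind is needed, in view of Landau damping [15]. The results of [16] suggest that the instability persists in $H^s$ for $s<3/2$, which we have not proved.

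4. Multiplying by Maxwellians in the transverse velocities extends the instability to periodic boxes in any dimension.

5. The condition $\mu\le1/300$ is used only in Lemma 3.2. We expect the theorem to hold for all mass ratios, with other constants in (H).

6. Collisions of frequency $\gamma$ smooth out a bucket of width $|t|^{-1}$ in a time $t^{-2}/\gamma$. This is comparable to the growth time when $|t|\sim\gamma^{-1/3}$, that is, for a field of order $\gamma^{2/3}$. In [3] this scale is a saturation plateau. We conjecture that, in a current-carrying plasma, it is instead the threshold for subcritical growth.

## Appendix A. Fast particles: proof of Lemma 2.3

Write $A=-\partial_x\phi$, with $\phi$ of zero mean. In this appendix the subscript $s$ denotes a partial derivative in time, and a dot denotes the derivative along the trajectory.

For large $|P|$ we have $|V-v|\le C/|t|\le|v|/2$. Moreover

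$$
\frac d{ds}\Big(\frac{V^2}2+\phi\Big)=\phi_s=O(|s|^{-3}).
$$

So $V^2-v^2=O(t^{-2})$, which is the estimate on $V$.

For i), let $\varphi=\partial_x^{-1}\phi$. Then

$$
\phi_s=\frac d{ds}\frac{\varphi_s}V-\frac{\varphi_{ss}}V+\frac{\varphi_sA}{V^2},\qquad\varphi_{ss}=O(s^{-4}).
$$

Hence $w^2=v^2+2\phi(t,x)+O(t^{-2}|P|^{-1})$. Taking the square root gives i).

For ii), let $\xi$ be the derivative of $X$ with respect to $x$ or $v$, so that $\ddot\xi=(\partial_xA)\xi$. The quantities $\zeta=\xi/V$ and $\mathsf h=V\dot\xi-A\xi$ satisfy

$$
\dot\zeta=\mathsf h/V^2,\qquad\dot{\mathsf h}=-A_sV\zeta .
$$

For the $v$ derivative, $\zeta(t)=0$ and $\mathsf h(t)=v$. Integrating the two equations gives $|\mathsf h-v|\le C|P|^{-1}\sup|\mathsf h|$. So for large $R_0$,

$$
|\mathsf h|\le2|v|,\qquad|\dot\zeta|\le C/|v|,\qquad|\zeta|\le C|s|/|v| .
$$

The contribution of $e$ to $\mathsf h-v$ is then $O(|t|^{-1-\nu'})$. For $A^0=-\partial_x\phi^0$ we use

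$$
-A^0_sV=\frac d{ds}\phi_s^0-\phi^0_{ss}
$$

and integrate by parts, which gives a contribution $O(t^{-2}|v|^{-1})$. Thus $\mathsf h=v(1+O(m))$, and it follows that $\xi=(s-t)(1+O(m))$.

As $s\to-\infty$, $\dot\xi=\mathsf h/V+A\zeta$ converges locally uniformly to $\mathsf h(-\infty)/w$. This gives $\partial_vw=1+O(m)$.

For the $x$ derivative, $\zeta(t)=1/v$ and $\mathsf h(t)=-A(t,x)$. The same integration gives $|\mathsf h|\le Ct^{-2}+C|P|^{-1}\sup|\mathsf h|$. So $\partial_xw$ exists, is continuous, and is $O(t^{-2}|v|^{-1})$. ∎

## Appendix B. The adiabatic limit: proof of Lemma 3.1

By compactness, it suffices to consider a sequence along which $\delta\to0$ and $\psi$ converges in $C^1$. Constants may depend on $\alpha$.

**Bounds.** By (6), $|h|\le\|\psi'\|_\infty/\alpha$. For large $|p|$, the quantity $u=\operatorname{sgn}(p)\sqrt{p^2+2\psi}$ satisfies

$$
\dot u=-\alpha(1+\delta p)\,p/u .
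$$

Fix any sufficiently large $p_1$. If $p\ge p_1$ or $p\le-p_1/\delta$, it follows that $|p(\tau)|\ge C^{-1}(|p|+|\tau|)$ for $\tau\le0$. An integration by parts in (6) gives

$$
h=-\frac{\delta\psi}p+\delta\int_{-\infty}^0\mathrm e^{\beta\tau}\psi\,\Big(\frac\beta p-\frac{\dot p}{p^2}\Big)d\tau .
$$

Therefore

$$
|h|\le C\delta/|p|\qquad\text{if }p\ge p_1\text{ or }p\le-p_1/\delta. \tag{20}
$$

**Convergence in measure.** The function $Z=1+\delta p-h$ satisfies $\dot Z=-\beta Z$. Let $\tau_*\in[0,\infty]$ be the time that the backward orbit of a point needs to reach $p=p_1$.

An orbit starting in $|p|\le p_1$ stays until then in $\Omega=\{-3p_1\le p\le p_1\}$, because $\dot u<0$ on $u=-2p_1$. If $\tau_*=\infty$, then $Z$ is bounded along the backward orbit, so $Z=0$. With (20), we get in all cases

$$
h=1-\mathrm e^{-\beta\tau_*}+O(\delta)\qquad\text{for }|p|\le p_1. \tag{21}
$$

Without friction, almost every backward orbit outside the bucket has $p\to+\infty$. By continuous dependence, $\tau_*$ stays bounded along the sequence at almost every point of $\Omega\setminus\mathcal O$. So $h\to0$ almost everywhere outside the bucket.

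Inside the bucket, $\dot H=-\beta p^2$. Away from the center and the separatrix, $H$ changes by $-\beta J+O(\beta^2)$ over one period, and this period equals $dJ/dH$. Hence, for $0<J<J'<J_*$, a backward orbit goes from the level $J$ to the level $J'$ in a time

$$
\beta^{-1}\big(\log(J'/J)+o(1)\big).
$$

It never returns below that level. In particular, $\liminf\beta\tau_*\ge\log(J_*/J)$.

For the reverse inequality, fix an annulus $0<J_0\le J\le J_1<J_*$, and put $\tau_0=\beta^{-1}\log(J_*/J_0)$. Given $\epsilon>0$, choose $J'>\max(J_1,J_*-\epsilon)$. Choose also a fixed $\tau_1$ such that, eventually, $\{\tau_*>\tau_1\}\cap(\Omega\setminus\mathcal O)$ has measure at most $\epsilon$.

Consider the points of the annulus with $\tau_*>\tau_0+\tau_1$. After a backward time $\tau_0$, they lie either in this last set or in the layer $J'<J<J_*$. The backward flow expands area, so these points have measure at most $2\epsilon$.

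Cutting the bucket into thin annuli, we conclude that $\beta\tau_*\to\log(J_*/J)$ in measure. By (21), $h\to\mathbf 1_{\mathcal O}(1-J/J_*)$ in $L^1_{\rm loc}$.

**Uniform convergence.** In the sense of distributions,

$$
p\,\partial_yh+\partial_p(\dot p\,h)=-2\beta h-\delta\psi' .
$$

Let $\omega(p)$ be smooth, even, compactly supported, and zero near $0$. Testing with the odd function $\omega/p$ gives

$$
\partial_y\int\omega h\,dp=\int h\,\big[\dot p\,(\omega/p)'-2\beta\omega/p\big]\,dp. \tag{22}
$$

Let $\chi$ be the cutoff of Section 4.2. Take $\omega=\chi(p/R')-\chi(p/R)$ and let $R'\to\infty$. By (20) and the bound on $h$, the right-hand side of (22) is at most $C/R+C\beta\log(1/\delta)$. So the tail $1-\chi(p/R)$ contributes at most $C/R+o(1)$ to $\Pi N$.

The region $|p|\le\epsilon$ contributes at most $C\epsilon$. In between, (22) shows that the integrals are equicontinuous in $y$, so their convergence in $L^1$ is uniform. ∎

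## Appendix C. Regularity: proof of Lemma 3.4

Let $\varphi_\tau$ be the flow of the $C^1$ field $\mathbf u$, and let $\Lambda_0\ge1$ be a Lipschitz constant of $\mathbf u$. We have

$$
\det D\varphi_\tau=\mathrm e^{-\tau},\qquad W\circ\varphi_\tau=\mathrm e^{-\tau}W. \tag{23}
$$

For large $R_0$, the strip $Q=\{|P|\le R_0\}$ is forward invariant. By Lemma 2.3, $W$ is $C^1$ for $|P|\ge R_0$. If $W(z)\ne0$, the backward orbit of $z$ leaves $Q$, so $W$ is $C^1$ on the open set $\{W\ne0\}$. The field $\mathbf u$ does not vanish on this set.

Near a rest point $z_0$, the backward orbit of $z$ stays within distance one of $z_0$ for a time $\Lambda_0^{-1}\log(1/|z-z_0|)$. By (23),

$$
|W(z)|\le C|z-z_0|^{1/\Lambda_0}.
$$

By nondegeneracy, $|\mathbf u(z)|\ge C^{-1}|z-z_0|$. Hence $G=\mathbf 1_Q|W|/|\mathbf u|^2$ belongs to $L^q$ for $1<q<2/(2-1/\Lambda_0)$.

On $\{W\ne0\}$, let $Y=\nabla^\perp W$. Differentiating (23) gives $Y\circ\varphi_\tau=D\varphi_\tau\,Y$. So $Y$ and $\mathbf u$ solve the same linearized equation along orbits.

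Decompose $Y=\omega\mathbf u+Y_\perp$, with $Y_\perp$ orthogonal to $\mathbf u$. Since $\mathbf u\cdot\nabla W=-W$, we have $|Y_\perp|=|W|/|\mathbf u|$. Moreover

$$
\dot\omega=\frac{(D\mathbf u\,Y_\perp)\cdot\mathbf u+Y_\perp\cdot(D\mathbf u\,\mathbf u)}{|\mathbf u|^2},\qquad\text{so}\qquad|\dot\omega|\le2\Lambda_0\frac{|W|}{|\mathbf u|^2}.
$$

The function $\omega$ is bounded on $\partial Q$. Therefore, on $Q\cap\{W\neq0\}$,

$$
|\omega|\le C+2\Lambda_0\int_0^\infty G\circ\varphi_{-\tau}\,d\tau .
$$

By (23), $\|G\circ\varphi_{-\tau}\|_{L^q}=\mathrm e^{-\tau/q}\|G\|_{L^q}$. It follows that $\nabla W\in L^q(Q\cap\{W\ne0\})$.

The functions $\operatorname{sgn}(W)(|W|-\epsilon)_+$ are thus bounded in $W^{1,q}_{\rm loc}$. They converge uniformly to $W$ as $\epsilon\to0$, which proves the lemma. ∎
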